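# A constructive non-commutative quantum Lovász Local Lemma on expanders, without a spectral gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Quantum Lovász Local Lemma guarantees a common null state for local projectors that have small rank and overlap few others. Efficient algorithms for preparing this state are known when the projectors commute, and more generally when every sub-Hamiltonian has an inverse-polynomial spectral gap.

We remove both assumptions for all instances whose interaction hypergraph expands on sets of logarithmic size. The price is a factor in the Lovász conditions that depends only on the local dimension and the expansion. We give two algorithms. One reaches fidelity $1-\varepsilon$ with the exact ground space, in polynomial time for fixed local parameters, however small the gap. The other reaches energy $\varepsilon$ per constraint, with an exponent independent of those parameters.

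As an application, we solve random $k$-QSAT in polynomial time at every density below $2^k/(8ek^2)$, even for adversarially chosen projectors. This covers the whole range in which Ambainis, Kempe and Sattath proved that solutions exist. The problem for non-expanding hypergraphs remains open.

## 1 Introduction and Background

The Lovász Local Lemma [7] shows that rare events with few dependencies can all be avoided at once. Moser and Tardos [15], completing a line of work begun by Beck [5], showed how to find an outcome that avoids them.

Ambainis, Kempe and Sattath proved a quantum version (QLLL). Let $\Pi_1,\dots,\Pi_m$ be non-zero projectors on $n$ qudits of dimension $d\ge2$, where $\Pi_i$ acts on a set $[i]$ of at most $k$ qudits. Write $R(\Pi)=\operatorname{rank}(\Pi)/d^n$ for the relative dimension of a projector, and likewise for a subspace. Let $\Gamma(i)=\{j\ne i:[j]\cap[i]\neq\emptyset\}$. A state is *satisfying* if every $\Pi_i$ annihilates it, and $P_{\rm sat}$ denotes the projector onto the satisfying states.

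**Theorem 1 (Ambainis, Kempe and Sattath [3]).** *If there are $x_i\in[0,1)$ with $R(\Pi_i)\le x_i\prod_{j\in\Gamma(i)}(1-x_j)$ for all $i$, then a satisfying state exists.*

The lemma extends to Shearer's bound [17], which is tight [10].

The main application in [3] is to random $k$-QSAT, in which $\alpha n$ rank-one projectors act on random $k$-sets of qubits. Such an instance is satisfiable with high probability if $\alpha\le 2^k/(12ek^2)$. This is still the best known order of magnitude, and the threshold is at most $(1+o(1))2^k/k$ [16]. For $\alpha>1$, generic projectors have no product solution [11], so the states in question are entangled.

Cubitt and Schwarz [6] stated a constructive QLLL for commuting projectors, and gave non-commutative versions conditional on conjectures about the quantum Moser–Tardos process. A gap in their commutative proof is discussed in [8], and nothing below depends on that proof. The symmetric commuting case was established in [4, 18].

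The strongest general result is due to Gilyén and Sattath. It involves the *uniform gap* $\gamma$, the smallest non-zero eigenvalue of any of the $2^m$ Hamiltonians $\sum_{i\in S}\Pi_i$.

**Theorem 2 (Gilyén and Sattath [8]).** *If $|\Gamma(i)|<D$ and $R(\Pi_i)\le 1/(eD)$ for all $i$, then a state $\varepsilon$-close to the satisfying subspace can be prepared with $\operatorname{poly}(n,m,1/\gamma,\log(1/\varepsilon))$ local operations.*

Their analysis extends to Shearer's condition and includes the commuting case, where $\gamma\ge1$. But the Lovász conditions give no control over $\gamma$, which can be exponentially small (Example 19). Recent general-purpose algorithms for frustration-free Hamiltonians also depend on a gap [12]. To our knowledge, no unconditional polynomial-time algorithm was known even for random $k$-QSAT in its entangled phase.

## 2 Results

For a set $U$ of indices, put $[U]=\bigcup_{i\in U}[i]$. A *cluster* is a non-empty set of indices that is connected in the graph defined by $\Gamma$. Components refer to the same graph.

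**Definition 3 (Sparsity).** *The excess of $U$ is $\operatorname{ex}(U)=\sum_{i\in U}|[i]|-|[U]|$. An instance is $(\sigma,\ell)$-sparse if $\operatorname{ex}(U)\le\sigma|U|$ whenever $|U|\le\ell$.*

When all supports have size $k$, this is the usual small-set expansion condition $|[U]|\ge(k-\sigma)|U|$. It concerns only the supports, and we need it only for logarithmic $\ell$. Random hypergraphs then satisfy it with $\sigma=3/2$ (Lemma 17). Girth of order $\log\log m$ suffices for $\sigma=2$ (Proposition 18).

In algorithmic statements, each $\Pi_i$ is given as a local matrix over $\mathbb Q(\mathrm i)$ with $b$-bit entries. Time counts classical operations and elementary quantum gates. Put $N=n+m+b+d^k$ and $D=1+\max_i|\Gamma(i)|$. The notation $\operatorname{poly}$ always means a polynomial of absolute constant degree.

**Theorem 4 (Constructive non-commutative QLLL).** *Let $0<\lambda,\varepsilon<1$ and $L=\lceil\ln(4m/\varepsilon)/\ln(1/\lambda)\rceil$. Let $\Pi_1,\dots,\Pi_m$ be arbitrary projectors forming a $(\sigma,kL)$-sparse instance. Suppose there are $x_i\in[0,1]$ with*
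$$(2d^2)^\sigma R(\Pi_i)\le\lambda\, x_i\prod_{j\in\Gamma(i)}(1-x_j)\qquad\text{for all } i. \tag{1}$$
*Then there are quantum algorithms that prepare:*

*(i) a state $\rho$ with $\operatorname{tr}[P_{\rm sat}\rho]\ge1-\varepsilon$, in time $\operatorname{poly}(N,1/\varepsilon,(Dd^k)^L)$;*

*(ii) a state $\rho$ with $\operatorname{tr}[\Pi_i\rho]\le\varepsilon$ for all $i$, in time $\operatorname{poly}(N,L,1/\varepsilon)$.*

For fixed $d,k,D,\lambda$, the first bound is polynomial in $N$ and $1/\varepsilon$. The two guarantees are called strong and weak convergence in [6]. Even the conditional theorems of [6] need time proportional to the inverse gap for strong convergence.

**Corollary 5.** *Fix $k$, $\sigma$ and $\lambda<1$. Consider a $(\sigma,kL)$-sparse instance of projectors of rank at most $r$, each acting on $k$ qubits. If each qubit lies in at most $\lambda 2^k/(8^\sigma erk)$ projectors, then fidelity $1-\varepsilon$ can be reached in time polynomial in $n$, $b$ and $1/\varepsilon$.*

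This follows by taking $x_i=1/(kg)$, where $g$ is the largest number of projectors on one qubit. Random hypergraphs have unbounded degree, but the same method applies to them.

**Theorem 6 (Random $k$-QSAT).** *Fix $d$, $k$, a rank $r<d^{k-4}$, a constant $c>0$ and a density*
$$0<\alpha<\frac{d^{k-2}}{2erk^2}.$$
*Choose $m=\lfloor\alpha n\rfloor$ supports independently and uniformly among the $k$-sets of qudits. With probability $1-o(1)$, every choice of projectors of rank at most $r$ on these supports is satisfiable. Moreover, with $\varepsilon=n^{-c}$, guarantee (i) can be met in polynomial time, and guarantee (ii) in time $\operatorname{poly}(N,1/\varepsilon)$.*

For rank-one projectors on qubits the density bound is $2^k/(8ek^2)$, which exceeds $1$ for $k\ge12$.

Theorem 4 does not contain Theorem 2, since it needs expansion and loses the factor $(2d^2)^\sigma$. It also does not settle the conjectures of [6], which concern a different algorithm. Its advantage is that it assumes nothing about the projectors beyond their ranks and supports.

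There are two obstacles to overcome. The first is that measuring one projector can spoil others. Following [8], we therefore measure the joint kernel of all constraints checked so far. We do not resample after a failure. We freeze the failed constraint's qudits and treat them later, as in the algorithms of Beck and Alon [5, 1]. Its neighbours are strengthened so that they no longer involve those qudits, as in the gluing lemma of [3].

The second obstacle is that measuring a joint kernel appears to require resolving its gap. We expand the kernel projector over clusters by inclusion–exclusion. This is a standard device, which Mann and Waite [13] apply to dimensions under a stability hypothesis. Our main new ingredient is Lemma 9. It implies that, for almost all initial states, the terms of large clusters vanish *exactly* throughout the algorithm. The remaining terms act on logarithmically many qudits and can be computed by Gaussian elimination, which is insensitive to small eigenvalues.

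Section 3 proves Theorem 4(i), and Section 4 proves Theorem 4(ii). Section 5 treats random instances. Section 6 examines the expansion hypothesis, and Section 7 lists open problems.

## 3 A Constructive Proof of the Non-Commutative QLLL

For $B\subseteq[i]$, define the *shadow* $\Pi_i^B$ as the smallest projector that acts only on $B$ and dominates $\Pi_i$. Its local range is spanned by the vectors $(1\otimes\langle z|)\xi$, where $\xi$ lies in the local range of $\Pi_i$ and $z$ runs over a basis for the qudits $[i]\setminus B$. Minimality and a count of these vectors give
$$\Pi_i\le\Pi_i^B\le\Pi_i^{B'}\quad(B'\subseteq B),\qquad R(\Pi_i^B)\le d^{2|[i]\setminus B|}R(\Pi_i). \tag{2}$$
In particular $\Pi_i^\emptyset=1$. A state annihilated by $\Pi_i^B$ continues to satisfy $\Pi_i$ whatever is done outside $B$.

The algorithm works in rounds. A round on an index set $I$ maintains a set $S$ of checked constraints and a set $J$ of frozen ones. For the current $J$, write
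$$Q_j=\Pi_j^{[j]\setminus[J]},\qquad H_T=\sum_{j\in T}Q_j,$$
and let $P_T$ be the projector onto $\ker H_T$.

**Algorithm 1: one round on $I$.**

1. Reset the qudits $[I]$ to the maximally mixed state. Set $S=J=\emptyset$.
2. While $S\cup J\ne I$, take the least $i\in I\setminus(S\cup J)$ and run Test$(S,i)$.
   - If it passes, add $i$ to $S$.
   - If it fails, let $S'=\{j\in S:[j]\cap[i]\subseteq[J]\}$ and run Release$(S,S')$. Then replace $S$ by $S'$ and add $i$ to $J$.
3. Return $J$.

In the *ideal* round, Test is the measurement $\{P_{S\cup\{i\}},1-P_{S\cup\{i\}}\}$, with the first outcome a pass, and Release does nothing.

**Lemma 7.** *A round makes at most $\nu=(k+1)m$ tests. In the ideal round, the state lies in the range of $P_S$ after every iteration.*

*Proof.* Each test moves an index into $S$ or $J$. No index leaves $J$. An index leaves $S$ only when another of its qudits joins $[J]$, which happens at most $k$ times.

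Since $P_{S\cup\{i\}}\le P_S$, both outcomes preserve the range of $P_S$. A pass leaves the state in the range of $P_{S\cup\{i\}}$. After a failure, $Q_j$ is unchanged for every $j\in S'$. ∎

An ideal round thus satisfies every constraint in $I\setminus J$, regardless of what later happens to $[J]$. We must show that $J$ is small and that the tests can be implemented.

### 3.1 Witness words

Throughout Sections 3.1 and 3.2, all indices and clusters lie in $I$, and all vectors are states of the qudits $[I]$.

**Definition 8.** *A word is a sequence $(i_1,B_1),\dots,(i_t,B_t)$, possibly empty, such that*
$$[i_s]\setminus[\{i_1,\dots,i_{s-1}\}]\subseteq B_s\subseteq[i_s]\qquad\text{for all } s.$$
*Its support is $\{i_1,\dots,i_t\}$ and its operator is $\Pi_{i_t}^{B_t}\cdots\Pi_{i_1}^{B_1}$. For a vector $\phi$, let $\mathcal W_J(\phi)$ be the span of the vectors $W\phi$, where $W$ is the operator of a word whose support contains $J$.*

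So a letter may ignore only qudits that belong to the constraints of earlier letters. Appending $(j,[j]\setminus[J])$ to a word whose support contains $J$ gives another word. Hence
$$Q_j\,\mathcal W_{J'}(\phi)\subseteq\mathcal W_{J'\cup\{j\}}(\phi)\subseteq\mathcal W_{J'}(\phi)\qquad\text{whenever } J'\supseteq J. \tag{3}$$

Give each cluster the weight
$$w(U)=(2d^2)^{\operatorname{ex}(U)}\prod_{j\in U}R(\Pi_j).$$

**Lemma 9.** *For each cluster $U$ there is a subspace $Z_U$ with $1-R(Z_U)\le w(U)$ and the following property. If $U$ is a component of the support of some prefix of a word, then the operator of that word annihilates $Z_U$.*

*Proof.* Consider partitions $F=(F_j)_{j\in U}$ of $[U]$ with $F_j\subseteq[j]$, allowing empty parts. Define
$$Y_F=\prod_{j\in U}\Pi_j^{F_j},\qquad Z_U=\bigcap_F\ker Y_F.$$
The factors of $Y_F$ act on disjoint qudits, and $\sum_j|[j]\setminus F_j|=\operatorname{ex}(U)$. So (2) gives $R(Y_F)\le d^{2\operatorname{ex}(U)}\prod_{j\in U}R(\Pi_j)$.

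If qudit $v\in[U]$ lies in $a_v$ members of $U$, the number of partitions is $\prod_va_v\le\prod_v2^{a_v-1}=2^{\operatorname{ex}(U)}$. Codimension is subadditive under intersection, so $1-R(Z_U)\le w(U)$.

Now let $W$ be the operator of a prefix whose support has $U$ as a component. Assign each $v\in[U]$ to the first index $j$ in the prefix with $v\in[j]$. That index lies in $U$, so this defines a partition $F$.

Fix $j\in U$, and write $W=W''\Pi_j^BW'$, where $(j,B)$ is the first letter with index $j$. Definition 8 gives $F_j\subseteq B$, so $\Pi_j^B=\Pi_j^B\Pi_j^{F_j}$ by (2). No earlier letter acts on $F_j$, so $\Pi_j^{F_j}$ commutes with $W'$. Therefore $W=W\Pi_j^{F_j}$.

This holds for every $j\in U$, so $W=WY_F$. Thus the prefix annihilates $Z_U$, and so does the whole word. ∎

The same subspace works for words of every length, with any number of repeated letters. This is why no gap will appear.

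Call a cluster *large* if it has at least $L$ members. Define
$$Z=\bigcap_{L\le|U|\le kL}Z_U,\qquad \Omega_L=\sum_{L\le|U|\le kL}w(U),\qquad Z^{(i)}=\bigcap_{U\ni i}Z_U,$$
where $U$ ranges over clusters. Then $R(Z)\ge1-\Omega_L$.

**Corollary 10.** *If $\phi\in Z$ and $J$ contains a large cluster, then $\mathcal W_J(\phi)=0$. The same holds if $\phi\in Z^{(i)}$ and $i\in J$.*

*Proof.* Given a word whose support contains a large cluster, take the shortest prefix whose support has a large component $U$. Distinct components occupy disjoint qudits, so the last letter of this prefix joins at most $k$ earlier components. Each has fewer than $L$ members, so $L\le|U|\le kL$ and Lemma 9 applies. For the second statement, apply Lemma 9 to the component of $i$ in the support of the whole word. ∎

Call an implementation of a round *algebraic* if, for every initial vector $\phi$ and every sequence of outcomes, the unnormalised state after each iteration lies in $\mathcal W_J(\phi)$.

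**Proposition 11.** *An algebraic round returns a set containing a large cluster with probability at most $\Omega_L$. It returns a set containing $i$ with probability at most $\sum_{U\ni i}w(U)$.*

*Proof.* Write the maximally mixed state as the uniform mixture over an orthonormal basis that extends a basis of $Z$. By Corollary 10, the first event has probability zero for the basis vectors in $Z$. The others have total weight at most $\Omega_L$. For the second event, use $Z^{(i)}$. ∎

### 3.2 Expanding a test over clusters

For $U\subseteq S\cup\{i\}$, define the Hermitian operator
$$O_U=\sum_{T\subseteq U}(-1)^{|U\setminus T|}P_T.$$

**Lemma 12.** *(a) $O_U$ is a linear combination of products of the $Q_j$, $j\in U$, in each of which every $j\in U$ occurs.*

*(b) If $P_S\chi=\chi$, then*
$$(1-P_{S\cup\{i\}})\chi=-\sum_{\substack{U\text{ a cluster}\\ i\in U\subseteq S\cup\{i\}}}O_U\chi. \tag{4}$$

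*Proof.* (a) Choose a polynomial $f(x)=\sum_sf_sx^s$ with $f(0)=1$ that vanishes at every non-zero eigenvalue of every $H_T$, $T\subseteq U$. Then
$$P_T=f(H_T)=\sum_sf_s\sum_{j_1,\dots,j_s\in T}Q_{j_s}\cdots Q_{j_1}.$$
In $O_U$, a sequence whose set of indices is $C$ has coefficient $f_s\sum_{C\subseteq T\subseteq U}(-1)^{|U\setminus T|}$. This vanishes unless $C=U$.

(b) Möbius inversion gives $P_{S\cup\{i\}}=\sum_{U\subseteq S\cup\{i\}}O_U$, with $O_\emptyset=1$. Any non-empty $U$ absent from (4) has a component $C\subseteq S$. Since $C$ and $U\setminus C$ occupy disjoint qudits, $P_T=P_{T\setminus C}P_{T\cap C}$ for $T\subseteq U$. Hence $O_U=O_{U\setminus C}O_C$. Finally, $P_T\chi=\chi$ for all $T\subseteq C$, so $O_C\chi=0$. ∎

The polynomial $f$ may have enormous degree and coefficients. It is used only in the analysis.

It follows that **the ideal round is algebraic**. Initially $\phi\in\mathcal W_\emptyset(\phi)$. A pass applies a polynomial in the $Q_j$, which preserves $\mathcal W_J(\phi)$ by (3). By Lemmas 7 and 12, a failure acts as a combination of products that all contain $Q_i$. So it sends the state into $\mathcal W_{J\cup\{i\}}(\phi)$.

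### 3.3 The number of frozen constraints

**Algorithm 2: the solver.** Set $I_0=\{1,\dots,m\}$. For $t=0,\dots,L$, run a round on $I_t$ and call its output $I_{t+1}$. Return the register.

**Lemma 13.** *Assume the hypotheses of Theorem 4. Then $\Omega_L\le m\lambda^L\le\varepsilon/4$. Suppose that $I_1$ contains no large cluster and that the later rounds are algebraic. Then each index survives to $I_{L+1}$ with probability at most $\lambda^L$.*

*Proof.* Put $x_j'=x_j\prod_{l\in\Gamma(j)}(1-x_l)$. Select each index $j$ independently with probability $x_j$. For a cluster $U\ni i$, let $\partial U$ be the set of its outside neighbours. The probability that $U$ is the selected component containing $i$ is
$$\prod_{j\in U}x_j\prod_{l\in\partial U}(1-x_l)\ge\prod_{j\in U}x'_j.$$
These events are disjoint, so $\sum_{U\ni i}\prod_{j\in U}x_j'\le1$.

For $|U|\le kL$, sparsity and (1) give $w(U)\le\lambda^{|U|}\prod_{j\in U}x_j'$. Summing over $i$ gives $\Omega_L\le m\lambda^L$.

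If $I_1$ has no large cluster, this bound on $w(U)$ applies to every cluster in every later round. By Proposition 11, an index survives each of those $L$ rounds with conditional probability at most $\lambda$. ∎

Suppose the rounds are ideal and $j\in I_t\setminus I_{t+1}$. At the end of round $t$, the state is annihilated by the shadow of $\Pi_j$ on $[j]\setminus[I_{t+1}]$. Later rounds act only on $[I_{t+1}]$, so $\Pi_j$ remains satisfied. The ideal solver therefore outputs a satisfying state with probability at least $1-2m\lambda^L\ge1-\varepsilon/2$. This proves existence without using Theorem 1.

### 3.4 An efficient quantum algorithm

Truncate (4) by setting
$$M=-\sum_{\substack{U\text{ a cluster},\ |U|<L\\ i\in U\subseteq S\cup\{i\}}}O_U.$$
The *truncated test* is the Hadamard test for $e^{\mathrm i\pi M}$. Its Kraus operators are $(1+e^{\mathrm i\pi M})/2$ for a pass and $(1-e^{\mathrm i\pi M})/2$ for a failure. Let $C_L$ be the number of clusters with fewer than $L$ members.

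**Lemma 14.** *On an initial vector $\phi\in Z$, a round with truncated tests agrees exactly with the ideal round. A truncated test can be implemented to error $\delta$ in time $\operatorname{poly}(N,C_L,d^{kL},1/\delta)$.*

*Proof.* Suppose $\chi\in\mathcal W_J(\phi)$ and $P_S\chi=\chi$. By (3) and Lemma 12(a), $O_U\chi\in\mathcal W_{J\cup U}(\phi)$. This space is zero for large $U$, by Corollary 10. So (4) gives $M\chi=(1-P_{S\cup\{i\}})\chi$.

Let $\psi$ be the state of the ideal round before a test. Both $P_{S\cup\{i\}}\psi$ and $(1-P_{S\cup\{i\}})\psi$ satisfy the conditions on $\chi$. Thus $M$ acts on them as $0$ and $1$ respectively, and the truncated test produces exactly these two vectors. Induction over the tests proves the first claim.

For the second, enumerate the clusters by adding one index at a time. Each $O_U$ in $M$ acts on at most $kL$ qudits and is a signed sum of at most $2^L$ kernel projectors. The shadows and these projectors can be computed exactly from the input by Gaussian elimination over $\mathbb Q(\mathrm i)$, in time $\operatorname{poly}(b,d^{kL})$.

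The norms of the terms of $M$ sum to at most $2^LC_L$. A first-order product formula with $O(4^LC_L^2/\delta)$ steps therefore approximates the controlled $e^{\mathrm i\pi M}$ to within $\delta/2$. Each factor is an explicit unitary on at most $kL$ qudits and one control qubit. It can be compiled to the required precision within the stated time. ∎

*Proof of Theorem 4(i).* Run Algorithm 2 with truncated tests. The initial state is a mixture in which vectors of $Z$ have weight at least $1-\varepsilon/4$. On those vectors the first round is ideal, and $I_1$ contains no large cluster. The later rounds then have no terms to truncate, so they too are ideal. By Lemma 13, the output is satisfying with probability at least $1-\varepsilon/2$.

There are at most $(L+1)\nu$ tests, and we implement the whole circuit with total error at most $\varepsilon/2$. Every cluster with fewer than $L$ members is the set visited by some walk of $2L$ steps that may pause. Hence $C_L\le mD^{2L}$, which gives the running time. ∎

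## 4 Converging in Energy

The exponent in Theorem 4(i) comes from computing with whole clusters. We now give another algebraic implementation of Algorithm 1 that never does so. It keeps the energy of the checked constraints small instead of zero. The difficulty is to ensure that this energy grows only additively, and that a test cannot fail merely because of energy already present.

### 4.1 A transfer measurement

Fix $\Delta>0$. For $\tau\ge0$, let $g_\tau(x)$ equal $1$ for $x\le\tau$, equal $0$ for $x\ge\tau+\Delta$, and be linear in between. Let $E_S(\tau)$ be the span of the eigenvectors of $H_S$ with eigenvalue at most $\tau$.

The *transfer from $(S,\tau)$ to $(S',\tau')$* is defined as follows. Put
$$A=g_{\tau'}(H_{S'})\,g_\tau(H_S),\qquad G=|1\rangle\langle0|\otimes A+|0\rangle\langle1|\otimes A^\dagger.$$
Prepare an ancilla in $|0\rangle$, apply $e^{-\mathrm i\pi G/2}$, and measure the ancilla. Outcome $1$ is a pass. With $|A|=(A^\dagger A)^{1/2}$, the Kraus operators are
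$$K_{\rm fail}=\cos(\pi|A|/2),\qquad K_{\rm pass}=-\mathrm iA\,\frac{\sin(\pi|A|/2)}{|A|},$$
where the quotient is extended continuously to zero. By interpolation on finite spectra, both are polynomials in the $Q_j$.

**Lemma 15.** *Let $\psi\in E_S(\tau)$.*

*(a) The range of $K_{\rm pass}$ lies in $E_{S'}(\tau'+\Delta)$, and $K_{\rm fail}\psi\in E_S(\tau+\Delta)$.*

*(b) If $S'=S\cup\{i\}$ and $\tau'=\tau$, then $K_{\rm fail}$ acts on $\psi$ as a polynomial in the $Q_j$ whose monomials all contain $Q_i$.*

*(c) If $S'\subseteq S$ and $\tau'=\tau+2\Delta$, then $\|K_{\rm fail}^h\psi\|^2\le\frac{\tau'}{h\Delta}\|\psi\|^2$ for every integer $h\ge1$.*

*Proof.* (a) The range of $A$ lies in $E_{S'}(\tau'+\Delta)$. The range of $A^\dagger A$ lies in $E_S(\tau+\Delta)$, so every function of $A^\dagger A$ preserves that subspace.

(b) Choose a polynomial $p$ agreeing with $g_\tau$ on the spectra of $H_S$ and $H_S+Q_i$. Choose a polynomial $f$ agreeing with $\cos(\pi\sqrt x/2)$ on the spectrum of $A^\dagger A$ and at $x=1$. Then
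$$K_{\rm fail}=f\big(p(H_S)\,p(H_S+Q_i)^2\,p(H_S)\big).$$
The monomials without $Q_i$ sum to $f(p(H_S)^4)$. Since $p(H_S)\psi=\psi$, this operator sends $\psi$ to $f(1)\psi=0$.

(c) Write $g=g_\tau(H_S)$. We have $g_{\tau'}(x)^2\ge1-x/\tau'$ for $x\ge0$, and $H_{S'}\le H_S$. Also $g$ vanishes on eigenvalues above $\tau'-\Delta$. Hence
$$A^\dagger A\ge g\,(1-H_S/\tau')\,g\ge(\Delta/\tau')\,g^2.$$
For $x\in[0,1]$ we have $\cos^{2h}(\pi x/2)\le(1-x^2)^h\le(1+hx^2)^{-1}$. Inversion reverses the order of positive definite operators, and $g\psi=\psi$. Therefore
$$\|K_{\rm fail}^h\psi\|^2\le\langle\psi|(1+hA^\dagger A)^{-1}|\psi\rangle\le\langle\psi|\big(1+h\Delta g^2/\tau'\big)^{-1}|\psi\rangle=\frac{\|\psi\|^2}{1+h\Delta/\tau'}.\qquad∎$$

### 4.2 An efficient quantum algorithm

Given $0<\eta<1$, put $\Delta=\eta/(4\nu)$, $h=\lceil4m\nu/\eta\rceil$ and $\tau_t=4t\Delta$. In iteration $t=0,1,\dots$, the *soft* round uses the following subroutines.

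- Test$(S,i)$ is the transfer from $(S,\tau_t)$ to $(S\cup\{i\},\tau_t)$.
- Release$(S,S')$ repeats the transfer from $(S,\tau_t+\Delta)$ to $(S',\tau_t+3\Delta)$ until it passes. After $h$ failures, the whole algorithm aborts and outputs its register.

**Proposition 16.** *The soft round is algebraic and aborts with probability at most $\eta$. Conditioned on any sequence of outcomes that returns $J$, every $Q_j$ with $j\in I\setminus J$ has expectation at most $\eta$. The round can be implemented to error $\delta$ in time $\operatorname{poly}(N,1/\eta,1/\delta)$.*

*Proof.* We show by induction that the state before iteration $t$ lies in $E_S(\tau_t)\cap\mathcal W_J(\phi)$. This holds for $t=0$, since $H_\emptyset=0$.

After a pass, the state lies in $E_{S\cup\{i\}}(\tau_t+\Delta)\cap\mathcal W_J(\phi)$, by Lemma 15(a) and (3). After a failure, it lies in $E_S(\tau_t+\Delta)\cap\mathcal W_{J\cup\{i\}}(\phi)$, by parts (a) and (b). A successful Release then moves it into $E_{S'}(\tau_{t+1})$, and keeps it in $\mathcal W_{J\cup\{i\}}(\phi)$ by (3). Adding $i$ to $J$ does not change $H_{S'}$. This completes the induction.

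The final energy of $H_S$ is at most $\tau_\nu=\eta$. By Lemma 15(c), each of the at most $m$ calls to Release aborts with conditional probability at most $4\nu/h\le\eta/m$.

For the implementation we use two results of [9]. Both assume a block-encoding of a Hermitian operator $H$, that is, a unitary with $H$ as its top-left block.

- If $f$ is a real polynomial of degree $q$ with $|f|\le1/2$ on $[-1,1]$, then $f(H)$ can be block-encoded to error $\delta'$ with $O(q)$ calls. The circuit can be computed in time $\operatorname{poly}(q,\log(1/\delta'))$.
- The unitary $e^{-\mathrm isH}$ can be implemented to error $\delta'$ with $O(|s|+\log(1/\delta'))$ calls.

Each $Q_j$ is the average of the identity and an explicit reflection on at most $k$ qudits. So $H_S/m$ has an efficient block-encoding as a linear combination of unitaries. The function $x\mapsto g_\tau(mx)$ is $(m/\Delta)$-Lipschitz. By Jackson's theorem, it is within $\delta'$ on $[-1,1]$ of an efficiently computable polynomial of degree $O(m/(\Delta\delta'))$.

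We thus obtain block-encodings of $g_\tau(H_S)/4$, then of $A/16$, and then of $G/16$, with error $O(\delta')$. Simulating $G/16$ for time $8\pi$ implements a transfer. A round has at most $\nu+mh$ transfers, so it suffices to take $\delta'$ to be a small multiple of $\delta/(\nu+mh)$. ∎

*Proof of Theorem 4(ii).* Run Algorithm 2 with soft rounds and $\eta=\varepsilon/(4(L+2))$. Fix $j$. By Propositions 11 and 16 and Lemma 13, the probability that no completed round removes $j$ from the index set is at most $\Omega_L+\lambda^L+(L+1)\eta$.

If round $t$ removes $j$, then the shadow of $\Pi_j$ on $[j]\setminus[I_{t+1}]$ has expectation at most $\eta$. The rest of the algorithm is a channel on $[I_{t+1}]$, so it preserves this expectation. Hence
$$\operatorname{tr}[\Pi_j\rho]\le\Omega_L+\lambda^L+(L+2)\eta\le3\varepsilon/4.$$
Implementing the rounds with total error $\varepsilon/4$ completes the proof. ∎

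## 5 Application: Random $k$-QSAT

Propositions 11 and 16 and Lemma 14 hold for every instance and every $L$. To apply them to random supports, we estimate the cluster weights directly.

**Lemma 17.** *In the model of Theorem 6, for all $\mu\ge1$ and $u\ge1$,*
$$\mathbb E\sum_{\text{clusters }U,\ |U|=u}\mu^{\operatorname{ex}(U)}\le n\,(e\alpha k^2\mu)^u\exp(\mu^kk^2u^2/n). \tag{5}$$
*If $\ell=O(\log n)$, then with probability $1-o(1)$ every non-empty $U$ with $|U|\le\ell$ has $\operatorname{ex}(U)<3|U|/2$.*

*Proof.* Fix $u$ indices and a tree on them. Reveal their supports in an order in which each follows its parent. Let $s_t$ count the qudits of the $t$-th support that lie in earlier supports, so that $\operatorname{ex}(U)=\sum_ts_t$.

A new support contains a given qudit of its parent with probability $k/n$. Given that, it contains a second previously seen qudit with probability at most $(k-1)ku/(n-1)\le k^2u/n$. Summing over the parent's qudits, we get for $t\ge2$
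$$\mathbb E\big[\mu^{s_t}\mathbf 1\{\text{the support meets its parent}\}\mid\text{earlier supports}\big]\le\frac{\mu k^2}{n}\Big(1+\frac{\mu^kk^2u}{n}\Big).$$
Every cluster has a spanning tree. There are $\binom mu u^{u-2}\le(e\alpha n)^u$ choices of indices and tree. Multiplying this by the $u-1$ conditional bounds gives (5).

For the second claim, draw the $ku$ qudits of $u\le\ell$ fixed supports one at a time. For large $n$, each lies in an earlier support with conditional probability at most $2k\ell/n$. The probability that some $U$ violates the claim is therefore at most
$$\sum_{u\ge1}(\alpha n)^u\,2^{ku}\,(2k\ell/n)^{3u/2}=o(1).\qquad∎$$

*Proof of Theorem 6.* Put $\lambda=2e\alpha k^2r/d^{k-2}<1$ and $L=\lceil(c+2)\ln n/\ln(1/\lambda)\rceil$. For large $n$, (5) with $\mu=2d^2$ gives
$$\mathbb E\,\Omega_L\le\frac{2n\lambda^L}{1-\lambda}=O(n^{-c-1}).$$
With $\mu=1$ it gives $\mathbb E\,C_L=n^{O(1)}$. By Markov's inequality and Lemma 17, the following hold with probability $1-o(1)$:

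- $\Omega_L\le\varepsilon/4$, even with every rank set to $r$;
- $C_L=n^{O(1)}$;
- $\operatorname{ex}(U)<3|U|/2$ whenever $1\le|U|\le L$.

These events depend only on the supports. Fix supports for which they hold, and any projectors on them.

Run one round on all the constraints. Except with probability $\varepsilon/4$, it does not return a set $J$ containing a large cluster. We now show how to satisfy such a $J$ by acting only on $[J]$.

In a component $U$ of $J$, the number of pairs consisting of a constraint and one of its shared qudits is at most $2\operatorname{ex}(U)<3|U|$. So some $j\in J$ shares at most two qudits with the rest of $J$. Let $B$ be the set of its other qudits. By (2), $R(\Pi_j^B)\le rd^{4-k}<1$.

Prepare $B$ in a state annihilated by $\Pi_j^B$, delete $j$ from $J$, and repeat. No later step touches $B$. This satisfies all the frozen constraints in time $\operatorname{poly}(N,1/\varepsilon)$, up to circuit error, and leaves the shadows of the others undisturbed.

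With an ideal round, this proves satisfiability. With truncated tests, it gives guarantee (i) by Lemma 14, since $C_L$ and $d^{kL}$ are polynomial in $n$. With a soft round and $\eta=\varepsilon/4$, it gives $\operatorname{tr}[\Pi_j\rho]\le\Omega_L+2\eta\le3\varepsilon/4$ by Proposition 16. In both cases we allow $\varepsilon/4$ for circuit errors. ∎

## 6 The Expansion Hypothesis

Sparsity follows from a mild condition on girth, which can be checked efficiently.

**Proposition 18.** *If the bipartite incidence graph of constraints and qudits has girth greater than $2+2\log_{5/3}((k+1)\ell)$, then the instance is $(2,\ell)$-sparse.*

*Proof.* Suppose $|U|\le\ell$ and $\operatorname{ex}(U)>2|U|$. Take the subgraph formed by $U$ and the $s$ qudits shared by its members. It has $|U|+s\le(k+1)\ell$ vertices and $s+\operatorname{ex}(U)$ edges, with $s\le\operatorname{ex}(U)$. Its average degree is therefore at least $8/3$.

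A graph of girth $2h$ and average degree $a\ge2$ has at least $2\sum_{j<h}(a-1)^j$ vertices [2]. So the subgraph has girth $2h$ with $(5/3)^{h-1}\le(k+1)\ell$, a contradiction. ∎

Sparsity does not imply a gap, so Theorem 4 cannot be deduced from Theorem 2.

**Example 19.** Take qubits $v_0,\dots,v_t$. Let $\Pi_0$ forbid $|1\rangle$ on $v_0$. For $1\le j\le t$, let $\Pi_j$ forbid $2|10\rangle-|01\rangle$ on $v_{j-1}v_j$. Pad each forbidden vector to $k$ qubits with new qubits in the state $|0\rangle$. This instance has $\sigma=1$, and meets the hypotheses of Corollary 5 for $k\ge10$ and $\lambda=1/2$.

Let $e_j$ be the basis state whose only $1$ is at $v_j$. The span of the $e_j$ is invariant under $H=\sum_j\Pi_j$. The forbidden vectors in this span, $e_0$ and $2e_{j-1}-e_j$, form a basis of it, so $H$ is positive definite there. But the normalisation of $\sum_j2^je_j$ has energy at most $4^{-t}$. Hence $\gamma\le4^{-t}$ for this instance, and for every instance that contains it.

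How little expansion is enough? In Lemma 9 we need only the partitions induced by an ordering of $U$. Such a partition is determined by an acyclic orientation of the dependency graph on $U$. An acyclic orientation is determined by its out-degrees, as one sees by removing sinks one at a time. So there are at most $D^{|U|}$ such partitions, and Theorem 4 also holds with $Dd^{2\sigma}$ in place of $(2d^2)^\sigma$.

For bounded rank, bounded $D$ and large $k$, this allows $\sigma=\theta k$ for any fixed $\theta<1/2$. The method stops at exactly this point.

**Example 20.** Arrange $m\ge\max(L,3)$ blocks of $k/2$ qudits in a ring. Let $\Pi_j$ project onto the maximally entangled state of blocks $j$ and $j+1$. Then $\sigma=k/2$ and $\Pi_j\Pi_{j+1}\Pi_j=d^{-k}\Pi_j$. It follows that
$$\|\Pi_{j+L-1}\cdots\Pi_{j+1}\Pi_j\phi\|=d^{-k(L-1)/2}\,\|\Pi_j\phi\|.$$
A vector annihilated by all words with a large cluster must therefore be satisfying already. Such vectors have relative dimension at most $(1-d^{-k})^{\lfloor m/2\rfloor}$, which tends to zero as $m$ grows. This is a limitation of our argument, and not a hardness result.

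## 7 Conclusions

On expanding hypergraphs, the states promised by the QLLL can be prepared efficiently without commutativity or a spectral gap, at the cost of the factor $(2d^2)^\sigma$ in the Lovász conditions. Small gaps do occur in these instances. However, those within small clusters can be handled by exact linear algebra, and large clusters act only on a subspace of negligible relative dimension. For random $k$-QSAT, this gives a polynomial-time algorithm at densities of the best known satisfiable order, $2^k/k^2$.

The main open problem is to remove the expansion hypothesis. Example 20 suggests that this will require control of amplitudes as well as ranks. It is also open whether Shearer's bound can be reached on expanders without a gap, and whether the dependence on $1/\varepsilon$ in Theorem 4(i) can be made polylogarithmic.
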